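# Hartshorne's conjecture for Fano, Calabi–Yau and Cohen–Macaulay varieties of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth Fano or Calabi–Yau subvariety of complex projective space is a complete intersection once its dimension is large compared with its codimension $c$. The bound is quadratic in $c$, and linear when the index is at least $c$. We also prove a sharp criterion in terms of the index, a degree-independent bound for arithmetically Cohen–Macaulay varieties, and the splitting of almost Fano bundles of rank $r$ on $\mathbb P^n$ for $n>3r$.

## 1. Introduction

We work over $\mathbb C$. Throughout, $X\subset\mathbb P^N$ is smooth and irreducible, of dimension $n$, codimension $c\ge1$ and degree $d$, with hyperplane class $H$ and normal bundle $\mathcal N$.

Hartshorne [Ha] conjectured that $X$ is a complete intersection if $n>2c$. Correspondingly, vector bundles of small rank on projective space are expected to split. Ancona–Peternell–Wiśniewski [APW] proved that a rank two bundle $E$ on $\mathbb P^n$, $n\ge4$, splits if $\mathbb P(E)$ is Fano. Yasutake [Ya] extended this to almost Fano bundles, those with $-K_{\mathbb P(E)}$ nef and big.

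The Fano case of Hartshorne's conjecture is stated separately in [IR, Conjecture 3.2]. The main known cases of the conjecture are these.

- Fano and Calabi–Yau varieties of codimension two, by Ballico–Chiantini [BC], building on Ran [Ra]. See also Park [Pa].
- Varieties cut out by quadrics (Ionescu–Russo [IR]) or by few equations (Faltings [Fa], refined by Netsvetaev).
- Varieties of small degree, by Barth–Van de Ven, Bertram–Ein–Lazarsfeld [BEL] and Park [Pa]. Fedorov [Fe] recently settled the range $d\le n-1$.
- Arithmetically Cohen–Macaulay varieties of codimension two or three, by the structure theorems of Hilbert–Burch and Buchsbaum–Eisenbud.

Fano varieties of codimension $c$ can have degree about $(n/c)^c$, far beyond these degree bounds. To my knowledge, no dimension bound depending only on $c$ was known for Fano varieties with $c\ge3$, or for arithmetically Cohen–Macaulay varieties with $c\ge4$. We prove such bounds in every codimension.

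If $n\ge c+2$, then $K_X=-\iota H$ for an integer $\iota$, the *index*. The condition $\iota\ge0$ says that $X$ is Fano or Calabi–Yau, or equivalently that $X$ is not of general type.

**Theorem A.** *There is an absolute constant $C\geq 200$ with the following property. Suppose $n\ge Cc$ and $X$ is not of general type. Then there are integers $1\le a_1\le\dots\le a_c$ with*
$$c(\mathcal N)=\prod_s(1+a_sH),\qquad \sum_t h^0(\mathcal O_X(t))z^t=\frac{\prod_s(1-z^{a_s})}{(1-z)^{N+1}},$$
*and $X$ is a complete intersection if $\iota+a_c\ge c+2$. In particular, $X$ is a complete intersection if $\iota\ge c$, or if $n\ge c^2+c$.*

**Theorem B.** *If $\omega_X\cong\mathcal O_X(-\iota)$ with $\iota>(N+1)/2$, then $X$ is a complete intersection.*

Theorem B is sharp: $\mathrm{Gr}(2,5)\subset\mathbb P^9$ and the spinor tenfold in $\mathbb P^{15}$ have $\iota=(N+1)/2$.

**Theorem C.** *Put $\beta(c)=c(2^{c-1}+1)^2$.*

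1. *If $N\ge\beta(c)$ and $H^q(\mathcal O_X(t))=0$ for $0<q<n$ and all $t$, then $X$ is a complete intersection. This applies if $X$ is arithmetically Cohen–Macaulay, or is not of general type.*
2. *Let $S$ be a regular local ring containing $\mathbb Q$, with $\dim S>\beta(c)$. Let $S/I$ be Cohen–Macaulay of codimension $c$, and a complete intersection on the punctured spectrum. Then $I$ is generated by $c$ elements.*

**Theorem D.** *Let $E$ be a vector bundle of rank $r$ on $\mathbb P^n$. Then $E$ is a direct sum of line bundles in each of these cases:*

1. *$\mathbb P(E)$ is Fano and $n>2r$;*
2. *$-K_{\mathbb P(E)}$ is nef and $n>3r$.*

The constant $C$ is effective but very large, and we do not reach the conjectured range $n>2c$. For small $c$, the explicit bound of Theorem C is better. For example, it gives $N\ge75$ when $c=3$.

**Methods.** Section 3 develops Ran's use of multisecant lines [Ra] in arbitrary codimension. The equations of $X$ are found one at a time from its Hilbert function, as also in [Fe]. Section 4 shows that the Chern roots of $\mathcal N$ are integers, using the Schwarzenberger conditions and two Diophantine estimates. Section 5 reaches the same conclusion for large index by using lines. Section 6 applies a Schur functor to a minimal free resolution. Section 7 uses exterior powers of monads, an idea of Mohan Kumar–Peterson–Rao [KPR].

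## 2. Chern roots

Assume $n\ge3c$. The Barth–Larsen theorem [La] gives $\pi_j(\mathbb P^N,X)=0$ for $j\le n-c+1$. Hence $H^j(X,\mathbb Z)=H^j(\mathbb P^N,\mathbb Z)$ for $j\le n-c$, and we can write
$$c(\mathcal N)=\prod_{s=1}^c(1+a_sH).$$
The complex numbers $a_s$, the *Chern roots*, are the roots of a monic integer polynomial. The self-intersection and adjunction formulas give
$$\prod a_s=d,\qquad \sum a_s=N+1-\iota.$$
Since $\mathcal N(-1)$ is globally generated, $\prod(t+a_s-1)$ has nonnegative coefficients. So every real Chern root is at least $1$.

**Lemma 2.1.** *Suppose $n\ge3c$ and $\iota\ge0$.*

1. *$H^q(\mathcal O_X(t))=0$ for $0<q<n$ and all $t$.*
2. *The ring $R=\bigoplus_tH^0(\mathcal O_X(t))$ has Hilbert series $P(z)/(1-z)^{N+1}$, where $P=(1-z)^ch(z)$. The polynomial $h$ has nonnegative integer coefficients and degree $n+1-\iota$, with $h(0)=1$ and $h(1)=d$.*
3. *$P(e^{-x})\equiv\prod_s(1-e^{-a_sx})\pmod{x^{N+1}}$.*
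4. *If all $a_s$ are integers, then $P(z)=\prod_s(1-z^{a_s})$.*

*Proof.* (1) Kodaira vanishing covers every case except $\iota=t=0$. In that case, Barth–Larsen and the Hodge decomposition give the vanishing for $q\le n-c$, and Serre duality gives the rest.

(2) By (1), $R$ is Cohen–Macaulay, and $h$ is the Hilbert series of an Artinian reduction by linear forms. Its degree is $n+1-\iota$ because the last $t$ with $H^n(\mathcal O_X(t))\ne0$ is $-\iota$.

(3) Both sides compute $\operatorname{ch}(\mathcal O_X)$ on $\mathbb P^N$. For the left side use a free resolution of $R$. For the right side use Grothendieck–Riemann–Roch and $d=\prod a_s$.

(4) The difference has degree at most $N+1$. It vanishes at $0$, and to order at least $N+1$ at $1$. ∎

## 3. A secant criterion

**Proposition 3.1.** *Suppose $n\ge3c$, $\iota\ge0$, and the Chern roots are integers $a_1\le\dots\le a_c$ with $\iota+a_c\ge c+2$. Then $X$ is a complete intersection.*

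*Proof.* The numerical hypothesis is equivalent to
$$\sum_{s<c}(a_s-1)\le n-c.\tag{3.1}$$
We construct forms $f_s\in I_X$ of degree $a_s$ whose differentials are independent at every point of $X$.

Suppose $f_1,\dots,f_j$ have been constructed, where $0\le j\le c$, and let $Y$ be their zero scheme. It is smooth of dimension $N-j$ along the connected variety $X$. Every component of $Y$ has dimension at least $n$, and so meets $X$. Hence $Y$ is an irreducible, generically reduced complete intersection, and $(f_1,\dots,f_j)$ is prime. If $j=c$, then $Y=X$ and we are done.

Otherwise put $r=c-j$, $a=a_{j+1}$ and $V=\mathcal N_{X/Y}$. The bundle $V$ has rank $r$, and $c(V)=\prod_{s>j}(1+a_sH)$.

*Step 1: the next equation.* By Lemma 2.1(4), the degree $a$ part of the coordinate ring of $Y$ has dimension
$$\dim R_a+\#\{s>j:a_s=a\}>\dim R_a.$$
So some $f\in I_X$ of degree $a$ does not vanish on $Y$. Choose $p\in Y$ with $f(p)\ne0$.

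*Step 2: lines of maximal secancy.* Choose coordinates $(x:w)$ with $p=(0:\dots:0:1)$. Then $\mathbb P^N\setminus\{p\}$ is the total space of $\mathcal O(1)$ over the space $\mathbb P^{N-1}$ of lines through $p$. Write
$$f_s=\sum_{u=1}^{a_s}f_{s,u}(x)\,w^{a_s-u}\qquad(s\le j).$$
The lines through $p$ contained in $Y$ form the common zero set $\Lambda\subset\mathbb P^{N-1}$ of the $f_{s,u}$. We give $\Lambda$ its reduced structure. On $X$, the equations with $u=a_s$ follow from the others. By (3.1) there are at most $n$ others, so some line of $\Lambda$ meets $X$.

Let $k$ be the maximal length of $X\cap\ell$ for $\ell\in\Lambda$. Since $f|_\ell\neq0$, we have $1\le k\le a$. Let $\Gamma\subset\Lambda$ be the closed set where the length is $k$. We claim that $\dim\Gamma\ge c$.

Fix $\ell_0\in\Gamma$. The ideal of $X$ in $Y$ is generated by $r$ functions near the finite set $X\cap\ell_0$, because $V$ is free over the corresponding semilocal ring. The total space of $\mathcal O_\Lambda(1)^{\oplus k}$ parametrizes lines $\ell\in\Lambda$ together with $k$ ordered points of $\ell\setminus\{p\}$. It carries a universal divisor, finite and flat of degree $k$.

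Near an ordering of $X\cap\ell_0$, the condition that this divisor be a subscheme of $X$ is given by $kr$ equations. By maximality of $k$, their zero set maps to $\Gamma$ with finite fibres. Therefore
$$\begin{aligned}\dim\Gamma&\ge N-1-\sum_{s\le j}a_s+k-kr\\&=n-\sum_{s\le j}(a_s-1)-(k-1)(r-1)\\&\ge n-\sum_{s<c}(a_s-1)\ \ge\ c.\end{aligned}$$
Replace $\Gamma$ by a reduced irreducible component of maximal dimension.

*Step 3: $k=a$.* Let $T\subset Y$ be the total space of $\mathcal O_\Gamma(1)$, and let $D=X\cap T$ as a scheme. The map $D\to\Gamma$ is finite with fibres of constant length $k$, so it is flat. In particular $D$ is projective of dimension at least $c$.

Locally on $\Gamma$, the ideal of $D$ in $T$ is generated by a unique monic polynomial of degree $k$ in $w$. These polynomials glue to a section of $\mathcal O_T(k)$. We obtain a surjection of conormal sheaves
$$V^*|_D\twoheadrightarrow\mathcal O_D(-k).$$
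Thus $c_r(V(-k))=\prod_{s>j}(a_s-k)\,H^r$ vanishes on $D$. Since $\dim D\ge r$, we get $k=a_s$ for some $s>j$. As $k\le a$, this forces $k=a$.

*Step 4: transversality.* For $\ell\in\Gamma$, the nonzero form $f|_\ell$ has degree $a$ and vanishes on the length $a$ scheme $X\cap\ell$. So it generates the ideal of that scheme in $\ell$. Consequently the section $df\in H^0(V^*(a))$ vanishes nowhere on $D$.

If $df$ vanished somewhere on $X$, its zero locus would have a component of codimension $b\le r\le c$. By Barth–Larsen, the class of this component is a positive multiple of $H^b$. It would therefore meet $D$, a contradiction. So we may take $f_{j+1}=f$. ∎

## 4. Integrality of the Chern roots: proof of Theorem A

For a polynomial $U$, let $\|U\|$ be the sum of the absolute values of its coefficients. We need a classical type of estimate, going back to Bloch–Pólya, Schur and Erdős–Turán [ET].

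**Lemma 4.1.** *If $0\ne U\in\mathbb Z[z]$ vanishes to order $\mu$ at $1$, then for every integer $Q\ge1$,*
$$\mu\le\frac{\deg U}{Q}+Q\log\|U\|.$$

*Proof.* For each root $\zeta$ of $U$, put $\zeta_*=\zeta$ if $|\zeta|\le1$, and $\zeta_*=1/\bar\zeta$ otherwise. The function $\log\|U\|-\log|U(e^{it})|$ is nonnegative, and by Jensen's formula its mean is at most $\log\|U\|$. For $j\ge1$, its $j$-th Fourier coefficient has absolute value $|\sum\zeta_*^j|/(2j)$. Hence $|\sum\zeta_*^j|\le2j\log\|U\|$.

The Fejér kernel $1+2\operatorname{Re}\sum_{j=1}^{Q-1}(1-j/Q)z^j$ is nonnegative on the closed unit disc and equals $Q$ at $1$. Summing it over the $\zeta_*$ gives $\mu Q\le\deg U+Q^2\log\|U\|$. ∎

**Proposition 4.2.** *There is an absolute constant $C\ge200$ such that the Chern roots are integers whenever $n\ge Cc$ and $\iota\ge0$.*

*Proof.* Assume $n\ge200c$. We write $o(n)$ for a quantity whose ratio to $n$ tends to zero as $n/c\to\infty$, uniformly in $X$. Examples are $c$, $\log n$ and $c\log(n/c)$.

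*Step 1: the sum $A=\sum|a_s|$ is at most $40n$.* We may assume $A\ge2n$. Consider the entire functions
$$\varphi(x)=\frac{P(e^{-x})}{d\,x^c},\qquad\psi(x)=\prod_s\frac{1-e^{-a_sx}}{a_sx}.$$
By Lemma 2.1, $\varphi-\psi$ vanishes to order at least $n+1$ at $0$. Also $|\varphi(x)|\le e^{2n|x|}$ and $|\psi(x)|\le e^{A|x|}$.

Both functions are bounded by $e^n$ on $|x|=n/A$. Put $\rho=n/(eA)$. On $|x|=\rho$, the Schwarz lemma gives $|\varphi-\psi|\le2/e$, so $|\psi|\le e^{2n\rho+1}$. Since $\psi(0)=1$, Jensen's formula shows that $\psi$ has at most $2n\rho+1$ zeros in $|x|\le\rho/e$.

The zeros of $\psi$ are the numbers $2\pi ik/a_s$ with $0\neq k\in\mathbb Z$. Counted with multiplicity, the number in this disc is
$$\sum_s2\left\lfloor\frac{|a_s|\rho}{2\pi e}\right\rfloor\ge\frac{n}{\pi e^2}-2c.$$
Thus $n^2/A\ge n/24-3c>n/40$, as required.

*Step 2: at most $502$ roots are not integers.* Put $m=\lfloor(n-c)/2\rfloor$. By Barth–Larsen, a linear inclusion $\mathbb P^m\to\mathbb P^N$ is homotopic to a continuous map into $X$. The pullback of $\mathcal N$ is a topological vector bundle on $\mathbb P^m$ with Chern character
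$$\sum_se^{a_sH}=\sum_{k\le m}\Big(\sum_s\binom{a_s}{k}\Big)(e^H-1)^k.$$
The powers of $[\mathcal O(1)]-1$ form a basis of $K^0(\mathbb P^m)$. This gives the Schwarzenberger conditions:
$$\sum_sF(a_s)\in\mathbb Z\quad\text{for every integer-valued polynomial $F$ of degree at most }m.\tag{4.1}$$

We now take the norm of a binomial coefficient, in the spirit of [VV]. Put $l=\lfloor n/5\rfloor$ and
$$\gamma(x)=\binom{x+l}{2l+1}=\frac{x\prod_{u=1}^l(x^2-u^2)}{(2l+1)!}.$$
The product formula for $\sinh$ and the inequality $(l!)^2/(2l+1)!\le4^{-l}$ give
$$|\gamma(x)|\le4^{-l}e^{\pi|x|}\qquad(x\in\mathbb C).$$

Let $\Omega$ be the list of non-integer Chern roots, with multiplicity. Let $g$ be its length, and assume $g\ge1$. Let $B\in\mathbb Z[x]$ be the monic polynomial whose roots, all simple, are the distinct $a_s$ with $\gamma(a_s)\ne0$.

For $\alpha\in\Omega$ of multiplicity $\mu_\alpha$, the polynomial $B_\alpha=B/(x-\alpha)$ has algebraic integer coefficients and degree less than $c$. Since $2l+c\le m$, we can apply (4.1) to $\gamma(x)x^j$ for $j<c$. It follows that
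$$\sum_s\gamma(a_s)B_\alpha(a_s)=\mu_\alpha\gamma(\alpha)B'(\alpha)$$
is an algebraic integer, and it is nonzero. The product of these numbers over $\Omega$ is Galois invariant, so it has absolute value at least $1$.

The integer roots of $B$ exceed $n/5$, so by Step 1 there are fewer than $200$ of them. Hence
$$|B'(\alpha)|\le(40n)^{200}\prod_{\alpha'\in\Omega}(1+|\alpha|)(1+|\alpha'|).$$
Moreover, $\prod_{\alpha\in\Omega}(1+|\alpha|)\le\prod_s(1+|a_s|)\le(1+40n/c)^c$. Altogether,
$$1\le e^{40\pi n}\Big(4^{-l}\,c\,(40n)^{200}(1+40n/c)^{2c}\Big)^g.$$
The logarithm of the bracket is $-\frac{\log4}{5}n+o(n)$, which is at most $-n/4$ when $n/c$ is large. So $g\le160\pi<503$.

*Step 3: all roots are integers.* Put $M=2^g$, which is now bounded by an absolute constant. Let $\theta=z\,d/dz$, and define
$$J(z)=\prod_{a_s\in\mathbb Z}(1-z^{a_s}),\qquad \Phi(z)=\prod_{\alpha\in\Omega}(1-z^\alpha),\qquad L(x)=\prod_{\Omega'\subset\Omega}\Big(x-\sum_{\alpha\in\Omega'}\alpha\Big).$$
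Here $\Phi$ is a germ at $z=1$, and $\Omega'$ runs over the $M$ sublists of $\Omega$. We have $L\in\mathbb Z[x]$, $\|L\|\le(1+40n)^M$ and $L(\theta)\Phi=0$.

By Lemma 2.1(3), the rational function $G=P/J$ satisfies $G-\Phi=O((z-1)^{n+1})$. Therefore
$$U=J^{M+1}L(\theta)G\in\mathbb Z[z]$$
vanishes to order at least $n+1-M$ at $1$.

We bound the size of $U$. Both $P$ and $J$ have degree at most $40n$. Also $\|J\|\le2^c$ and $\|P\|\le2^cd\le(80n/c)^c$. Write $\theta^jG=U_j/J^{j+1}$, so that
$$U_0=P,\qquad U_{j+1}=J\,\theta U_j-(j+1)U_j\,\theta J.$$
Then $\deg U_j\le40n(j+1)$ and $\|U_{j+1}\|\le80n(j+1)2^c\|U_j\|$. Hence $\deg U\le40n(M+1)$ and $\|U\|\le e^{o(n)}$.

If $U\neq0$, Lemma 4.1 with $Q=80(M+1)$ gives $n+1-M\le n/2+o(n)$. This is false when $n/c$ is large, so $U=0$.

Now $G-\Phi$ solves a linear differential equation of order $M$ that is nonsingular at $1$. It vanishes there to order at least $n+1\ge M$, so $G=\Phi$. Thus $\prod_{\alpha\in\Omega}(1-e^{-\alpha x})=G(e^{-x})$ has period $2\pi i$. It vanishes to order $g$ at $0$, hence also at $2\pi i$. Each factor has simple zeros, so $e^{-2\pi i\alpha}=1$ for every $\alpha\in\Omega$. This contradicts the definition of $\Omega$. ∎

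*Proof of Theorem A.* Proposition 4.2, Lemma 2.1(4) and Proposition 3.1 give everything except the last sentence. If $\iota\ge c$, then either $X$ is linear, or $a_c\ge2$ and $\iota+a_c\ge c+2$. If $n\ge c^2+c$, then $a_c-1\ge(n+1-\iota)/c$ gives
$$\iota+a_c\ge1+\frac{n+1}{c}>c+2.\qquad∎$$

## 5. Large index: proof of Theorem B

Replacing $\mathbb P^N$ by the span of $X$ preserves the hypothesis, and linear spaces are complete intersections. So assume $X$ is nondegenerate with $c\geq1$. Put $\delta=n+1-\iota$, so that $c_1(\mathcal N(-1))=\delta H$. The hypothesis becomes
$$\iota\ge\delta+c+1.\tag{5.1}$$
Since $\iota>(n+1)/2$, Mori's theorem shows that $X$ is covered by lines. The lines through a general point $x$ form a smooth closed subvariety of $\mathbb P^{N-1}$ of pure dimension $\iota-2$ (see [IR, §2]).

*Step 1: $n\ge3c$.* We argue as in [Fe, Lemma 1.3]. Suppose $\delta<c$. On a line, the globally generated bundle $\mathcal N(-1)$ then has a trivial quotient. This lifts the line to a curve in the conormal variety $\mathbb P(\mathcal N(-1))$. The lift has anticanonical degree $\iota-\delta$ and is contracted by the map to the dual projective space.

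Its deformations through a fixed point form a family of dimension at least $\iota-\delta-2$. They are all contracted, so they are lines through one point in the contact locus of one hyperplane. This locus therefore has dimension at least $\iota-\delta-1\ge c$. Zak's theorem on tangencies [Za] bounds its dimension by $c-1$, a contradiction.

So $\delta\ge c$, and (5.1) gives $n\ge2\delta+c\ge3c$.

*Step 2: the Chern roots are integers.* Put $b_s=a_s-1$. Let $M$ be a component of the variety of lines through $x$, with hyperplane class $\eta$. Let $q:\mathcal U\to M$ be the universal line and $v:\mathcal U\to X$ the evaluation map.

For an integer $b\ge0$, the bundle $q_*v^*\mathcal O(b)=S^b(\mathcal O\oplus\mathcal O(1))$ has Chern character $(e^{(b+1)\eta}-1)/(e^\eta-1)$. So this expression equals $q_*(e^{bH}\operatorname{td}T_q)$. Both sides are polynomial in $b$, so the equality holds for all $b\in\mathbb C$.

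The sheaf $q_*v^*\mathcal N(-1)$ is locally free of rank $\delta+c$, and the higher direct image vanishes. Evaluation at $x$ maps it onto a trivial bundle of rank $c$. The kernel $W$ has rank $\delta$, and Grothendieck–Riemann–Roch gives
$$\operatorname{ch}W=\sum_s\frac{e^{b_s\eta}-1}{1-e^{-\eta}}\quad\text{in }\mathbb C[\eta]/(\eta^{\iota-1})\subset H^*(M,\mathbb C).$$
Hence $c(W)=\prod_{u=1}^\delta(1+y_u\eta)$ for some $y_u\in\mathbb C$. Multiplying the resulting congruence of power series by $1-e^{-\eta}$ gives
$$\sum_ue^{y_u\eta}+c\equiv\sum_ue^{(y_u-1)\eta}+\sum_se^{b_s\eta}\pmod{\eta^\iota}.$$
So the lists $(y_1,\dots,y_\delta,0,\dots,0)$ and $(y_1-1,\dots,y_\delta-1,b_1,\dots,b_c)$ have the same power sums up to order $\iota-1$. Their common length is $\delta+c\le\iota-1$, so they agree up to order. Counting the non-integers in each list shows that every $b_s$ is an integer.

Finally, (5.1) gives $\iota+a_c\ge c+2$, so Proposition 3.1 applies. ∎

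Ionescu and Russo derived the next statement from the Fano case of Hartshorne's conjecture. It now holds unconditionally.

**Corollary 5.1.** *If $\operatorname{Pic}X=\mathbb ZH$ and $X$ is Fano of index $\iota\ge3(n+1)/4$, then $X$ is a complete intersection.*

*Proof.* Assume $X$ is nondegenerate. The proof of [IR, Proposition 3.6(2)] shows, without any conjecture, that $2\iota\le2n-c+1$. Hence $N+2\le3n+3-2\iota\le2\iota$, and Theorem B applies. ∎

## 6. Cohen–Macaulay varieties: proof of Theorem C

A complex of finite free modules over a local ring $(S,\mathfrak m)$ is *minimal* if its differential vanishes modulo $\mathfrak m$.

**Lemma 6.1.** *Let $(S,\mathfrak m)$ be a Noetherian local ring containing $\mathbb Q$, and let $F$ be a minimal complex in homological degrees $0,\dots,\ell$. Suppose that for every prime $\mathfrak p\ne\mathfrak m$,*
$$\dim H_{\rm even}(F\otimes k(\mathfrak p))\le u,\qquad\dim H_{\rm odd}(F\otimes k(\mathfrak p))\le v.$$
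*If $\operatorname{depth}S>\ell(u+1)(v+1)$, then $\operatorname{rank}F_{\rm even}\le u$ and $\operatorname{rank}F_{\rm odd}\le v$.*

*Proof.* Let $\lambda$ be the rectangular partition with $u+1$ rows of length $v+1$. The symmetric group acts on $F^{\otimes|\lambda|}$ with Koszul signs. Let $\mathbb S_\lambda F$ be the direct summand cut out by a Young idempotent of shape $\lambda$. It is a minimal complex in degrees $0,\dots,\ell|\lambda|$. Its formation commutes with base change and, over a field, with homology.

By the hook theorem of Berele–Regev [BR], $\mathbb S_\lambda$ kills a graded vector space if and only if the even part has dimension at most $u$ and the odd part has dimension at most $v$.

Thus $\mathbb S_\lambda F\otimes k(\mathfrak p)$ is exact for every $\mathfrak p\ne\mathfrak m$, and $\mathbb S_\lambda F$ has homology of finite length. Since $\ell|\lambda|<\operatorname{depth}S$, the acyclicity lemma [PS] shows that it resolves its zeroth homology. That module has finite length and projective dimension less than $\operatorname{depth}S$, so it is zero by the Auslander–Buchsbaum formula.

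A bounded exact minimal complex is zero. Hence $\mathbb S_\lambda(F\otimes S/\mathfrak m)=0$, and the hook theorem gives the conclusion. ∎

*Proof of Theorem C.* In case (2), put $R=S/I$. In case (1), let $S$ be the coordinate ring of $\mathbb P^N$ and let $R=\bigoplus_tH^0(\mathcal O_X(t))$, both localized at the irrelevant ideal. In either case $R$ is a Cohen–Macaulay $S$-module of codimension $c$, and $\operatorname{depth}S>\beta(c)$. The minimal resolution $F$ of $R$ has length $c$.

For $\mathfrak p\ne\mathfrak m$, the module $R_\mathfrak p$ is either zero or the quotient of $S_\mathfrak p$ by a regular sequence of length $c$. In the second case, which does occur, $\dim H_j(F\otimes k(\mathfrak p))=\binom cj$. So $\operatorname{rank}F_j\ge\binom cj$ for every $j$.

Lemma 6.1 with $u=v=2^{c-1}$ shows that $F$ has total rank at most $2^c$. Hence $\operatorname{rank}F_j=\binom cj$ for every $j$. In particular $R$ is cyclic with $c$ relations, which proves both assertions. The last sentence of (1) follows from Lemma 2.1(1), since $N\ge\beta(c)$ implies $n\ge3c$. ∎

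## 7. Almost Fano bundles: proof of Theorem D

Assume $r\ge2$. Write $H^q_*(E)=\bigoplus_tH^q(E(t))$, and call a direct sum of line bundles *split*. Exterior powers of complexes are taken with Koszul signs. They preserve quasi-isomorphisms between bounded complexes of vector bundles.

Put $s=(n+1-c_1(E))/r$ and $t_k=ks-n-1$. If $\xi$ is the tautological class, then $-K_{\mathbb P(E)}=r(\xi+sH)$. So the $\mathbb Q$-twist $E\langle s\rangle$ is nef, and it is ample in case (1).

### Step 1: vanishing

We claim that for $k\ge1$ and $r-k<q<n-k$,
$$H^q_*(\Lambda^kE)\text{ is concentrated in degree }t_k,\text{ and is zero in case (1).}\tag{7.1}$$
This is clear for $k\ge r$, so let $k<r$.

Le Potier's theorem [Laz, Theorem 7.3.5] states that $H^q(\omega\otimes\Lambda^kV)=0$ for $q>r-k$ when $V$ is ample of rank $r$. It also holds for $V=E\langle\lambda\rangle$ with $k\lambda\in\mathbb Z$. To see this, pull back by a power map $f:\mathbb P^n\to\mathbb P^n$ that clears the denominator of $\lambda$, and use that $\omega$ is a direct summand of $f_*\omega$.

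Taking $\lambda=(t+n+1)/k$ gives the vanishing for $t>t_k$, and also for $t=t_k$ in case (1). For $t<t_k$, use Serre duality and apply the same argument to $\Lambda^{r-k}E=\Lambda^kE^*\otimes\det E$.

### Step 2: a Horrocks monad

There is a complex quasi-isomorphic to $E$ of the form
$$\mathcal L^{-1}\to B\to\mathcal L^1\to\dots\to\mathcal L^{r-1},\tag{7.2}$$
with the following properties. The $\mathcal L^j$ are split. The term $B$ is a vector bundle in degree $0$, with $H^q_*(B)=H^q_*(E)$ for $r\le q\le n-2$, and with no other intermediate cohomology.

To construct it, take a graded free resolution of $\tau_{\le r-1}R\Gamma_*(E)$ in degrees at most $r-1$, and sheafify it to a complex $\widetilde F$. Put $\mathcal L^j=\widetilde F^j$ for $j\ge1$, and $E'=\operatorname{coker}(\widetilde F^{-1}\to\widetilde F^0)$. The sequence
$$0\to E\to E'\to\mathcal L^1\to\dots\to\mathcal L^{r-1}\to0$$
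is exact. By construction, $H^q_*(E')=0$ for $1\le q<r$, and $H^q_*(E')=H^q_*(E)$ for $r\le q<n$. Generators of $H^1_*(E'^*)$ then give an extension $0\to\mathcal L^{-1}\to B\to E'\to0$ that kills $H^{n-1}_*$.

### Step 3: $B$ splits

By Horrocks' criterion it suffices to show that $H^q_*(B)=0$ for $r\le q\le n-2$. In case (1), this is (7.1).

In case (2), suppose $H^q_*(B)\neq0$ for some such $q$. Then $t_1$ is an integer. Twist $E$ so that $t_1=0$, and hence $t_2=n+1$. All intermediate cohomology of $B$ now lies in degree $0$.

The Koszul complex then shows that every class in $H^q(B)$ is induced by a map $\Omega^q\to B$. Dually, every functional on $H^q(B)$ is induced by a map $B\to\Omega^q$. Since $\Omega^q$ is simple, it is a direct summand of $B$.

Let $K=[\Omega^q\to\mathcal L^1\to\dots\to\mathcal L^{r-1}]$ and $K'=[\mathcal L^{-1}\to\Omega^q]$. The composite $K\to\Omega^q\to K'$ factors through (7.2). Hence
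$$\Lambda^2K\to\Lambda^2\Omega^q\to\Lambda^2K'$$
factors through $\Lambda^2E$ in the derived category.

The kernel of the first map consists of the terms $\Omega^q\otimes\mathcal L^j$ in degrees $1\le j\le r-1$, and split bundles in degrees $2,\dots,2r-2$. The cokernel of the second consists of $\Omega^q\otimes\mathcal L^{-1}$ in degree $-1$, and a split bundle in degree $-2$. So on hypercohomology $\mathbb H^p_*$, the first map is surjective and the second is injective whenever
$$2r-2\le p\le n-3,\qquad p\notin[q,q+r-2].\tag{7.3}$$
For such $p$, (7.1) forces $H^p(\Lambda^2\Omega^q(t))=0$ for all $t\ne n+1$.

On the other hand, for odd $j\le\min(q,n-q)$, the bundle $\Lambda^2\Omega^q$ has as a summand the Schur power of $\Omega^1$ with columns of lengths $q+j$ and $q-j$. Bott's theorem gives
$$H^{q+j}(\Lambda^2\Omega^q(q-j))\ne0,\qquad H^{q-1}(\Lambda^2\Omega^q(q+2))\ne0.$$
Both twists are at most $n$. If $q\ge2r-1$, take $p=q-1$. If $q\le2r-2$, take $p=q+j$, where $j$ is the odd member of $\{r-1,r\}$; then $p\le3r-2\le n-3$. In both cases (7.3) holds, a contradiction.

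### Step 4: exterior powers

After cancelling unit entries, (7.2) is the sheafification of a minimal complex $F$ of graded free modules in degrees $-1,\dots,b$, where $0\le b\le r-1$ and $F^b\ne0$.

Suppose $b=0$. If $F^{-1}\ne0$, the maximal minors of $F^{-1}\to F^0$ generate an ideal of height $n+1$. This exceeds the determinantal bound $r+1$. So $F^{-1}=0$ and $E$ splits.

Suppose $b\ge1$; we derive a contradiction. We have $F^{b-1}\ne0$, because $H^b(F)$ has finite length. Put $m=\operatorname{rank}F^b$. The complex $\Lambda^kF$ is minimal and lies in degrees $-k,\dots,b_k$. Its nonzero top term is
$$T_k=\begin{cases}S^kF^b,&b\text{ odd},\\ \Lambda^uF^b\otimes S^{k-u}F^{b-1}\text{ with }u=\min(k,m),&b\text{ even}.\end{cases}$$
By minimality, a homogeneous basis of $T_k$ minimally generates $H^{b_k}(\Lambda^kF)$. The hypercohomology spectral sequence gives $H^q(\Lambda^kF)=H^q_*(\Lambda^kE)$ for $q<n-k$.

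The numbers $w_k=b_k+k$ satisfy $w_1\le r$ and $2\le w_{k+1}-w_k\le r$. Let $k$ be the first index with $w_k>r$. Then $w_k\le2r<n$, so $r-k<b_k<n-k$. In case (1), this contradicts (7.1).

In case (2), we also have $w_{k+1}\le3r<n$. Give each homogeneous basis element $z$ of $F$ the weight $\epsilon(z)=\deg z-s$, where $\deg$ is the internal degree, and extend $\epsilon$ additively to products. By (7.1), every monomial basis element of $T_k$ and of $T_{k+1}$ has weight $-n-1$.

If $b$ is odd or $m>k$, comparing $T_k$ with $T_{k+1}$ gives $\epsilon(x)=0$ for every basis element $x$ of $F^b$. Then $T_k$ has weight $0$, a contradiction.

So $b$ is even and $m\le k$. Let $x_1,\dots,x_m$ be a basis of $F^b$, and let $y$ be a basis element of $F^{b-1}$. The same comparison gives
$$\epsilon(y)=0,\qquad\sum_j\epsilon(x_j)=-n-1.$$
By (7.1), the top two cohomology modules of $\Lambda^{k+1}F$ are concentrated in weight $-n-1$. The relations of the top one therefore have weight $-n$. It follows that the term preceding $T_{k+1}$ is generated in weights at most $-n$.

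That term contains the basis element $x_1\cdots\widehat{x_j}\cdots x_m\,y^{k+2-m}$, of weight $-n-1-\epsilon(x_j)$. Thus $\epsilon(x_j)\ge-1$ for all $j$. Summing gives $n+1\le m\le k\le w_k<n$, a contradiction. ∎
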